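\documentclass[10pt]{amsart}
\usepackage{amsmath, amsthm, amssymb}
\usepackage[margin=1.2in]{geometry}
\usepackage{esint}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\, \mathrm{d}}
\newcommand{\J}{\mathcal J}
\newcommand{\C}{\mathcal C}
\newcommand{\B}{\mathcal B}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\arccosh}{arccosh}
\numberwithin{equation}{section}

\title[Singular nonlocal free boundaries]{Singular free boundaries for nonlocal Bernoulli problems in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Minimizers of the one-phase Bernoulli problem for a general stable operator of order $2s$ with a smooth elliptic kernel are known to have regular free boundaries in the plane. We prove that this is false in $\R^3$. For every sufficiently small $s$, we construct a smooth, even, homogeneous, uniformly elliptic kernel and a minimizer whose positivity set is the union of two circular cones with a common vertex. The critical dimension for this class of problems is therefore three. In $\R^d$ we obtain singular sets of dimension $d-3$. The proof identifies a geometric equation as the limit of the Bernoulli condition when $s\to0$, constructs strict barriers for that equation, and transfers them to positive $s$.
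\end{abstract}

\maketitle

\section{Introduction}

Let $s\in(0,1)$, and let $K(x,y)=K(y,x)$ be a kernel on $\R^d$ with
\begin{equation}\label{e:ell}
\lambda|x-y|^{-d-2s}\le K(x,y)\le\Lambda|x-y|^{-d-2s}
\end{equation}
for some $\Lambda\ge\lambda>0$. The one-phase nonlocal Bernoulli problem in a bounded domain $\Omega$ is to minimize
\begin{equation}\label{e:J}
\J_K(u)=\iint_{\R^{2d}\setminus(\Omega^c)^2}K(x,y)|u(x)-u(y)|^2\dd y\dd x+|\{u>0\}\cap\Omega|
\end{equation}
among functions with given nonnegative values outside $\Omega$. Snelson and Teixeira \cite{ST} proved that minimizers grow like the $s$-th power of the distance to the free boundary $\partial\{u>0\}$. They raised the problem of the regularity of the free boundary when $K$ has some smoothness.

Freezing the coefficients of a smooth kernel leads to the \emph{smooth stable kernels}
\begin{equation}\label{e:stable}
K(x,y)=K(x-y),\qquad K(h)=\frac{a(h/|h|)}{|h|^{d+2s}},\qquad a\in C^\infty(\Sp^{d-1})\text{ even and positive}.
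\end{equation}
For these kernels, Ros-Oton and Weidner \cite[Theorem 1.4]{RW2} proved that the free boundary of every minimizer is $C^{1,\alpha}$ when $d=2$, and they pointed out that the case $d=3$ was open. The second-order counterparts of \eqref{e:stable} are all linearly equivalent to the Laplacian, for which free boundaries are smooth up to dimension six \cite{CJK,JS,OAI}. We show that in the nonlocal problem, singularities occur already in dimension three.

\subsection{Main results}

Let $u\in H^s_{\rm loc}(\R^d)$ satisfy $0\le u\le C(1+|x|)^s$, and let $v-u\in H^s(\R^d)$ have compact support. The difference $\J_K(v)-\J_K(u)$ is defined by subtracting the integrands, and it is the same for all large $\Omega$. As in \cite{RW2}, we call $u$ a \emph{global minimizer} if this difference is always nonnegative. We call it \emph{strict} if the difference vanishes only for $v=u$.

Write points of $\R^3$ as $x=(x',x_3)$, and for $\eps>0$ set
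\begin{equation}\label{e:cone}
\C=\{x_3>|x'|\}\cup\{x_3<-\eps|x'|\}.
\end{equation}

\begin{theorem}\label{t:main}
There exist $\eps,s_0>0$ with the following property. For every $s\in(0,s_0)$ there are a smooth stable kernel $K$ on $\R^3$ and a strict global minimizer $u$ of $\J_K$ such that
\[
\{u>0\}=\C .
\]
The function $u$ is continuous and homogeneous of degree $s$. Both $u$ and $K$ are invariant under rotations about the $x_3$-axis. The bounds for $a$, $1/a$, and the derivatives of $a$ do not depend on $s$.
\end{theorem}

The free boundary of $u$ is not even a topological manifold at the origin. Together with the planar theorem of \cite{RW2}, this shows that three is the first dimension in which the class \eqref{e:stable} admits singular minimizers.

The example extends to higher dimensions. It can also be placed in the setting of \cite{ST}, where exterior data are square integrable.

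\begin{corollary}\label{c:main}
Let $d\ge3$ and $s\in(0,s_0)$.
\begin{enumerate}
\item[(a)] For some smooth stable kernel on $\R^d$ there is a strict global minimizer with positivity set $\C\times\R^{d-3}$. The singular set of its free boundary has dimension $d-3$.
\item[(b)] There are a symmetric kernel satisfying \eqref{e:ellipticity2}, smooth off the diagonal and of the form \eqref{e:stable} for $|x-y|\le1$, and bounded, nonnegative, compactly supported exterior data, such that the minimizer of \eqref{e:J} in $B_1$ is unique and has positivity set $\C\times\R^{d-3}$ in $B_1$. Here
\begin{equation}\label{e:ellipticity2}
0<\inf_{x\ne y}|x-y|^{d+2s}K(x,y)\le\sup_{x\ne y}|x-y|^{d+2s}K(x,y)<\infty .
\end{equation}
\end{enumerate}
\end{corollary}

Thus no regularity theory that covers all elliptic kernels, however smooth, can give a singular set of codimension greater than three.

Our value of $s_0$ is not explicit, and we do not know the full range of $s$ for which such examples exist. We expect that there are none in $\R^3$ for $s$ close to $1$. The theorem makes no claim about the fractional Laplacian. For that operator, axially symmetric stable cones are flat when $d\le5$ \cite{FR}, so anisotropy is essential to our example.

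\subsection{Proof ideas}

When $s$ is small, a positive solution of the homogeneous equation in a domain $D$, vanishing outside $D$, is close to a multiple of $\chi_D$. We show that the Bernoulli condition, expanded to first order in $s$, says that
\[
H_a(x;D)=\mathrm{p.v.}\int\Big(\chi_D(x+h)-\frac12\Big)\frac{a(h/|h|)}{|h|^3}\dd h
\]
is constant on $\partial D$. Growth of order $|x|^s$ requires in addition that $D$ contain half of the mass of $a$ at infinity. Both conditions are linear in $a$, which makes it possible to design the kernel.

We place most of the mass of $a$ on directions slightly less steep than the generators of the two cones in \eqref{e:cone}. Lines with these directions cut very long chords from $\C$, and the lengths of the chords react strongly to a bending of the boundary. This produces a restoring force, which also resists the opening of a neck between the cones. A small mass on steep directions restores the half-mass condition. Taking $\eps$ small makes the lower cone much stiffer than the upper one, so that the two can be treated almost separately. The outcome is a pair of smooth sets $D^-\subset\C\subset D^+$ that are strict barriers for $H_a$.

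The strict inequalities decay like $|x|^{-3/2}$. To use them for $s>0$, we need an exact homogeneous solution, and error estimates with the same decay. We find the solution by adjusting two parameters in the kernel. We then deform it into a subsolution supported in $\overline{D^-}$ and a supersolution supported in $\overline{D^+}$, and minimality follows by sweeping with their dilations.

\subsection{Related work}

The classical problem goes back to Alt and Caffarelli \cite{AC}. Singular minimizing cones were excluded in dimension three in \cite{CJK}, in dimension four in \cite{JS}, and in dimensions five and six in the recent preprint \cite{OAI}. De Silva and Jerison \cite{DJ} found one in dimension seven. For local quasilinear energies, De Rosa, Neumayer, and Yu \cite{DNY} prove that the singular set has codimension greater than two, and they announce a singular minimizer in $\R^3$.

The problem for the fractional Laplacian was introduced in \cite{CRS}, and its singular set was studied in \cite{DS,EKPSS,FR}. For general kernels, optimal growth and nondegeneracy are due to \cite{ST,RW1}, improvement of flatness to \cite{RW2}, and higher regularity to \cite{BRW}.

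Several of our tools come from earlier work. Proving minimality of a cone with sub- and supersolutions is the method of \cite{BDG,DJ}, and Lemma \ref{l:crit} is a free boundary variant of the nonlocal extremal field theory of Cabr\'e, Erneta, and Felipe-Navarro \cite{CEF}. Morgan \cite{M} chose an anisotropy to make a given cone minimize a surface energy. Up to sign and normalization, $H_a$ is an anisotropic version of the $0$-fractional curvature of \cite{CDNP}, and our expansion in $s$ is related to the logarithmic Laplacian \cite{CW}. The limit of small order was used for nonlocal Lawson cones in $\R^7$ by D\'avila, del Pino, and Wei \cite{DdPW} and by Palatucci \cite{P}. The two-point argument in Lemma \ref{l:T} is of the type used in \cite{BCI}.

\subsection{Organization of the paper}

Section \ref{s:pre} contains basic estimates and a criterion for minimality. In Section \ref{s:limit} we construct the kernel and the barriers for $s=0$. Section \ref{s:exact} produces the homogeneous solution for small $s$, and Section \ref{s:min} proves that it is a minimizer.

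\section{Preliminary results}\label{s:pre}

\subsection{Notation and basic estimates}

Throughout, $s<1/20$, $\alpha=1/4$, and $\jb x=(1+|x|^2)^{1/2}$. A \emph{density} is a smooth, even, $0$-homogeneous function $a$ on $\R^3\setminus\{0\}$ that is invariant under rotations about the $x_3$-axis. Given a density, set
\[
k_s(h)=a(h)|h|^{-3-2s},\qquad K=sk_s,\qquad Lf(x)=\int(f(x)-f(y))K(x-y)\dd y .
\]
The factor $s$ is harmless, since multiplying $K$ by a constant only multiplies minimizers by a constant. The function $t_+^s$ is $s$-harmonic on the positive half-line. Hence, for every affine $\ell$ with $\ell(0)>0$,
\begin{equation}\label{e:half}
\int(\ell(0)^s-\ell(h)_+^s)\,k(h)\dd h=0
\end{equation}
whenever $k$ is even, homogeneous of degree $-3-2s$, and bounded on $\Sp^2$.

A \emph{defining function} of a smooth open set $D$ is a smooth $\rho_D$ with $D=\{\rho_D>0\}$ and $\nabla\rho_D\ne0$ on $\{\rho_D=0\}$. For $\C$ we fix an axially symmetric, $1$-homogeneous defining function $\rho$. Regularity conditions for $\C$ are always understood away from the origin. For $x\in\overline D$, let $\ell_x(h)=\rho_D(x)+\nabla\rho_D(x)\cdot h$. Locally uniformly in $x$, and uniformly in $s$, we have for bounded $t$
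\begin{equation}\label{e:basic}
\int_{B_t}|(\rho_D)_+^s(x+h)-(\ell_x)_+^s(h)|\dd h\le Ct^4,\qquad \int_{B_t(x)}|\nabla(\rho_D)_+^s|\le Ct^2 .
\end{equation}
Indeed, $|\rho_D(x+h)-\ell_x(h)|\le Ct^2$ on $B_t$, and near $\partial D$ both bounds follow by integrating along lines parallel to $\nabla\rho_D(x)$. Near the vertex of $\C$ one uses homogeneity.

A \emph{profile} on $D$ is a function $U=g(\rho_D)_+^s\le C\jb x^s$, where $g$ is positive and locally $C^\alpha$ on $\overline D$. Profiles are locally bounded and lie in $W^{2s,1}_{\rm loc}$, and hence in $H^s_{\rm loc}$. On $\partial D$ we define the \emph{Bernoulli quantity}
\[
\B[U]=c_s\,g^2\int_{\Sp^2}(\nabla\rho_D\cdot\theta)_+^{2s}a(\theta)\dd\theta,
\]
where
\[
c_s=2sI_s\int_1^\infty\frac{(t-1)^s}{t^{1+2s}}\dd t,\qquad I_s=\int_0^1\Big(\frac{1-\tau}\tau\Big)^s\dd\tau .
\]
If $x\notin\overline D$ tends to $y\in\partial D$, rescaling $h$ by $|\rho_D(x)|$ and using dominated convergence gives
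\begin{equation}\label{e:outside}
-2I_s\,g(y)\,|\rho_D(x)|^sLU(x)\to\B[U](y),
\end{equation}
locally uniformly in $y$.

\subsection{A criterion for minimality}

An \emph{admissible pair} consists of smooth open sets $D^\pm$, with $\overline{D^-}\subset\C$ and $\overline\C\subset D^+$, that satisfy the following conditions.
\begin{enumerate}
\item[(A1)] Every open ray from $0$ inside $\C$ meets $\partial D^-$ exactly once, and every open ray from $0$ outside $\overline\C$ meets $\partial D^+$ exactly once. These intersections are transversal.
\item[(A2)] There are smooth vector fields $X^\pm$ on $\R^3\setminus\{0\}$, homogeneous of degree $-1/2$, such that for large $|x|$ we have $x\in D^\pm$ if and only if $x+X^\pm(x)\in\C$.
\end{enumerate}

\begin{lemma}\label{l:crit}
Let $a>0$, and let $u$ be an $s$-homogeneous profile on $\C$ with $Lu=0$ in $\C$. Let $U^\pm$ be profiles on an admissible pair $D^\pm$, such that $U^\pm-u\to0$ at infinity and
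\[
\pm LU^\pm\ge0\quad\text{in }D^\pm,\qquad \pm(1-\B[U^\pm])>0\quad\text{on }\partial D^\pm .
\]
Then $u$ is a strict global minimizer of $\J_K$. The same holds for $u$ as a function on $\R^3\times\R^{d-3}$, for any smooth stable kernel $\hat K$ with $\int\hat K(h,h'')\dd h''=K(h)$.
\end{lemma}

\begin{proof}
The proof is the same in both cases, because $\hat K$ acts as $K$ on functions of the first three variables. At a positive maximum of $u-U^+$ or $U^--u$, the operator $L$ applied to that difference would be positive, contrary to the hypotheses. Hence $U^-_t\le u\le U^+_t$, where $U_t^\pm(x)=t^sU^\pm(x/t)$. Also $U_t^\pm\to u$ as $t\to0$.

\emph{Step 1: one step of the sweeping.} Write $\Delta f=f(x)-f(y)$. Suppose $\phi\le\zeta$, and put $w=\phi_+$ and $\vartheta=w^2/\zeta$, with $\vartheta=0$ where $w=0$. Then $0\le\vartheta\le w$, and
\begin{equation}\label{e:picone}
2\Delta\phi\,\Delta w-(\Delta w)^2\ge\Delta\zeta\,\Delta\vartheta .
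\end{equation}
If $w(x),w(y)>0$, this is the discrete Picone inequality, which reduces to the inequality of arithmetic and geometric means. If $w(x)>0=w(y)$, it reads $-2w(x)\phi(y)\ge-\vartheta(x)\zeta(y)$, which holds since $\phi(y)\le\min\{0,\zeta(y)\}$.

Let $f\ge0$ be a locally bounded competitor for $u$. Let $U_0,U_1$ be dilations of $U^+$ with positivity sets $D_0\subset D_1$, and suppose $f\le U_1$. Apply \eqref{e:picone} with $\phi=f-U_0$ and $\zeta=U_1-U_0$ to obtain
\[
(\Delta f)^2-(\Delta\min\{f,U_0\})^2\ge\Delta U_0\,\Delta(2w-\vartheta)+\Delta U_1\,\Delta\vartheta .
\]
The integral of the right side against $K$ converges absolutely, and it equals $2\int[(2w-\vartheta)LU_0+\vartheta LU_1]$. The only negative contribution comes from $LU_0$ on $(D_1\setminus D_0)\cap\{f>0\}$, where $2w-\vartheta\le\zeta=U_1$. Therefore
\begin{equation}\label{e:step+}
\J_K(f)-\J_K(\min\{f,U_0\})\ge\int_{(D_1\setminus D_0)\cap\{f>0\}}(1-2U_1|LU_0|).
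\end{equation}
Next let $U_0,U_1$ be dilations of $U^-$ with $D_0\subset D_1$, and suppose $f\ge U_0$. Taking $\phi=U_1-f$ and $\zeta=U_1-U_0$, we get
\[
(\Delta f)^2-(\Delta\max\{f,U_1\})^2\ge-\Delta U_1\,\Delta(2w-\vartheta)-\Delta U_0\,\Delta\vartheta .
\]
Now $LU_0,LU_1\le0$ almost everywhere, and $\vartheta=U_1$ on $(D_1\setminus D_0)\cap\{f=0\}$. So
\begin{equation}\label{e:step-}
\J_K(f)-\J_K(\max\{f,U_1\})\ge\int_{(D_1\setminus D_0)\cap\{f=0\}}(2U_1|LU_0|-1).
\end{equation}

\emph{Step 2: summation.} Let $v\ge0$ be a locally bounded competitor, equal to $u$ outside $B_R$. Choose $T$ so large that $v\le U_T^+$ and $B_R\subset TD^+$. Fix $t_*\in(0,T)$, and let $T=t_0>\dots>t_N=t_*$ be a geometric progression. Put $f_0=v$ and $f_{j+1}=\min\{f_j,U^+_{t_{j+1}}\}$. Summing \eqref{e:step+} gives
\[
\J_K(v)-\J_K(f_N)\ge\int_{\{v>0\}\setminus t_*D^+}(1-W_N),
\]
where $W_N=2U^+_{t_j}|LU^+_{t_{j+1}}|$ on $t_jD^+\setminus t_{j+1}D^+$. Write a point of this shell as $x=t_{j+1}^{1-\tau}t_j^\tau y$, with $y\in\partial D^+$ and $0\le\tau<1$. By transversality and \eqref{e:outside},
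\[
W_N(x)=(\B[U^+](y)+o(1))\,I_s^{-1}\Big(\frac{1-\tau}\tau\Big)^s\qquad\text{as }N\to\infty,
\]
uniformly on $B_R\setminus t_*D^+$. The last two factors form a rapidly oscillating periodic function of mean one. Hence $W_N$ converges weakly in $L^1$ to $\B[U^+](y)$.

For $x\notin\partial\C$, let $\beta(x)=|1-\B[U^\pm](y)|>0$, where $y$ is the point of $\partial D^\pm$ on the ray through $x$. Let $t_*\to0$, with $N\to\infty$ fast enough. Then $f_N\to\min\{v,u\}$, and Fatou's lemma gives
\[
\J_K(v)-\J_K(\min\{v,u\})\ge\int_{\{v>0\}\setminus\C}\beta .
\]
The same argument with \eqref{e:step-}, starting from $\min\{v,u\}$ and a dilation of $U^-$ that vanishes in $B_R$, gives
\[
\J_K(\min\{v,u\})-\J_K(u)\ge\int_{\C\setminus\{v>0\}}\beta .
\]
By truncating $v-u$, the sum of these two inequalities extends to unbounded $v\ge0$. Replacing $v$ by $v_+$ strictly lowers the energy unless $v\ge0$. So $u$ is a global minimizer. In the case of equality, $v\ge0$ and $\{v>0\}=\C$ up to a null set. Since $Lu=0$ in $\C$, we then have $0=\J_K(v)-\J_K(u)=\iint K\,(\Delta(v-u))^2$, and $v=u$.
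\end{proof}

\subsection{The logarithmic curvature}

A density $a$ is \emph{neutral} if $\int_{\Sp^2}(\chi_\C-\frac12)a=0$. For such $a$, for $D\in\{\C,D^\pm\}$, and for $x\in\partial D\setminus\{0\}$, the limit
\[
H_a(x;D)=\lim_{\kappa\to0,\ R\to\infty}\int_{\kappa<|h|<R}\Big(\chi_D(x+h)-\frac12\Big)k_0(h)\dd h
\]
exists and is continuous in $x$. It is unchanged when $x$ and $D$ are dilated together. So $H_a(\cdot\,;\C)$ takes one value $H_a^{\rm up}$ on the upper sheet of $\partial\C$ and one value $H_a^{\rm low}$ on the lower sheet. A neutral density is \emph{balanced} if these values agree, and then we denote them by $H_a(\C)$.

To compare $D^\pm$ with $\C$ at a far point $x$, we use the following change of variables. Let $X=X^\pm$, $R=|x|$, and $\xi=R^{-3/2}$. For a large fixed $M$, the map $\mathrm{id}+\xi X$ has an inverse $\Psi$ on $\{|y|>M/R\}$, with $|D^j(\Psi-\mathrm{id})|\le C_j\xi|y|^{-1/2-j}$. It maps $\C$ onto $D^\pm/R$, apart from subsets of $B_{2M/R}$. Put $y_0=(x+X(x))/R$ and $A=D\Psi(y_0)$, and define
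\begin{equation}\label{e:q}
q(y)=\frac{k_s(\Psi(y)-\Psi(y_0))\det D\Psi(y)-k_s(y-y_0)}\xi,\qquad q^0(h)=\frac{k_s(Ah)\det A-k_s(h)}\xi .
\end{equation}
We set $q=0$ in $B_{M/R}$. The function $q^0$ is even and homogeneous. Taylor's formula gives, uniformly in $s\ge0$ and in large $R$,
\begin{equation}\label{e:qbound}
\begin{aligned}
|q(y)|&\le C|y|^{-3/2}\jb y^{-5/2}&&\text{if }|y-y_0|\ge1/2,\\
|h|\,|q^0(h)|+|q(y_0+h)-q^0(h)|&\le C|h|^{-2-2s}&&\text{if }|h|\le1/2 .
\end{aligned}
\end{equation}

\begin{lemma}\label{l:decay}
For every balanced density $a$, we have $|H_a(x;D^\pm)-H_a(\C)|\le C\jb x^{-3/2}$ on $\partial D^\pm$.
\end{lemma}

\begin{proof}
Take $s=0$ and $R$ large. By the change of variables, the difference equals
\[
\xi\ \mathrm{p.v.}\int(\chi_\C-\tfrac12)\,q+O(R^{-3}).
\]
The principal value is not affected, because $\Psi(B_\kappa(y_0))$ is centrally symmetric up to an error $O(\kappa^2)$. In $B_{1/2}(y_0)$, replacing $q$ by $q^0$ and $\C$ by its tangent half-space changes the integral by a bounded amount, and what remains there vanishes by symmetry. The rest is bounded by \eqref{e:qbound}.
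\end{proof}

\section{Barriers for the limit problem}\label{s:limit}

This section proves the following statement, in which $s$ does not appear.

\begin{proposition}\label{p:limit}
There exist $\eps>0$, a positive balanced density $a_*$, an admissible pair $D^\pm$, and $c_*>0$ such that
\begin{equation}\label{e:strict}
\pm\big(H_{a_*}(\C)-H_{a_*}(x;D^\pm)\big)\ge c_*\jb x^{-3/2},\qquad x\in\partial D^\pm .
\end{equation}
\end{proposition}

We write $r=|x'|$ and $z=x_3$. By continuity, it is enough to consider points with $r>0$. In this section $\eps<1/100$, and $c,C$ are absolute constants unless a dependence is shown.

\subsection{Decomposition into lines}

For a slope $p>0$ and a point $x\in\partial E$, define
\[
h_p(x;E)=\fint_{\Sp^1}\lim_{\kappa\to0,\ T\to\infty}\Big(\int_{\kappa r<|t|<Tr}\chi_E(x+t(\omega,p))\frac{\dd t}{|t|}+\log\kappa-n\log T\Big)\dd\omega,
\]
where $n$ is the number of ends of the line that lie in $E$. For $\C$ and $D^\pm$, we have $n=0$ if $p<\eps$, $n=1$ if $\eps<p<1$, and $n=2$ if $p>1$. We write $x'\cdot\omega=r\cos\varphi$.

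A smooth, compactly supported measure $\nu$ on $(0,\infty)\setminus\{\eps,1\}$ determines a density $a_\nu$ through
\[
\int f(h)\,a_\nu(h)|h|^{-3}\dd h=\int\fint_{\Sp^1}\int_\R f(t(\omega,p))\frac{\dd t}{|t|}\dd\omega\dd\nu(p).
\]
This density is neutral exactly when $\int(n-1)\dd\nu=0$. In that case
\begin{equation}\label{e:lines}
H_{a_\nu}(x;D)=\int h_p(x;D)\dd\nu(p)+C_\nu,
\end{equation}
where $C_\nu$ is independent of $x$ and $D$.

Suppose that $E=\{|y'|^2<P(y_3)\}$ and $P(z)=r^2$. The proportion of $\omega$ for which $x+t(\omega,p)\in E$ is
\[
\frac12+\frac{\operatorname{sign}t}\pi S(G(t)),\qquad G(t)=\frac{P(z+pt)-r^2-t^2}{2rt},
\]
where $S=\arcsin$ on $[-1,1]$, extended by constants. Let $\sigma=P'(z)/(2r)$. We compare $E$ with the tangent quadric $\tilde E$ given by $\tilde P(w)=r^2+2r\sigma(w-z)+k(w-z)^2$, where $kp^2<1$. For this set,
\[
\tilde G(t)=p\sigma-(1-kp^2)\frac t{2r},
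\]
and the line meets $\tilde E$ in the interval between $0$ and $2r(p\sigma-\cos\varphi)/(1-kp^2)$. The mean of $\log(2|b-\cos\varphi|)$ is $\arccosh\max\{1,|b|\}$. Hence
\begin{equation}\label{e:quadric}
h_p(x;\tilde E)=-\log(1-kp^2)+\arccosh\max\{1,p|\sigma|\}.
\end{equation}
If $n=0$ for $E$, we also have
\begin{equation}\label{e:diff}
h_p(x;E)-h_p(x;\tilde E)=\frac1\pi\int_\R\big(S(G)-S(\tilde G)\big)\frac{\dd t}t .
\end{equation}
We abbreviate $\Theta(p)=-\log(1-p^2)$. This is the value of $h_p$ on the cone $\{y_3>|y'|\}$ for $p<1$.

\subsection{Two model sets}

Along the curves $z=r\mp r^{-1/2}$, with $P(z)=r^2$, one computes
\begin{equation}\label{e:model}
\sigma=\frac1{1\pm\frac12r^{-3/2}},\qquad \frac{P''}2=\frac{1\pm\frac54r^{-3/2}}{(1\pm\frac12r^{-3/2})^3}=1\mp\frac14r^{-3/2}+O(r^{-3}).
\end{equation}
Let $E^+=\{z>r-r^{-1/2}\}=\{r^2<P_+(z)\}$. By \eqref{e:model}, $P_+''\le2-c\min\{1,r^{-3/2}\}$ everywhere.

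Let $P_0$, defined for $z\ge2-\eps$, describe the increasing branch of $z=r+r^{-1/2}$, so that $P_0(2)=1$. Fix a smooth convex function $b$ with $b=0$ on $(-\infty,0]$ and $b(1)=2$. Put
\[
P_-(z)=P_0(z)-b\Big(\frac{2-z}\eps\Big)\qquad\text{for }z\ge2-\eps,
\]
and extend $P_-$ by negative values below. Let $E^-=\{r^2<P_-(z)\}$. This is the epigraph of a smooth radial function $Z$, with $0\le Z'<1$ and $r<Z\le r+2$, and $Z=r+r^{-1/2}$ for $r\ge1$. For $r\le1$ we have $Z'\le1/2$ and $Z\ge2-\eps$.

\begin{lemma}\label{l:model}
Let $x\in\partial E^\pm$ and $\xi=\min\{1,r^{-3/2}\}$.
\begin{enumerate}
\item[(a)] In the case of $E^-$, assume $r\ge C$. Then $\pm(\Theta(p)-h_p(x;E^\pm))\ge0$ for all $p<1$, and
\[
\pm\big(\Theta(p)-h_p(x;E^\pm)\big)\ge\frac{c\,\xi}{\sqrt{1-p+\xi}}\qquad\text{for }1-c\le p<1 .
\]
\item[(b)] For every $R_0$ there is $c_0=c_0(R_0)>0$ such that, if $r\le R_0$ and $1-c_0\le p<1$, then
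\[
h_p(x;E^-)\ge\Theta(p)+\log(z/r)+c_0 .
\]
\item[(c)] If $\eps/2\le p<\eps$, then $h_p(x;E^-)\ge\log_+(1/r)-C$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Take $k=1$, and note that $S'(y)\ge c(1-y)^{-1/2}$ on $(-1,1)$.

For $E^+$ we have $0<\sigma<1$, so $h_p(x;\tilde E)=\Theta(p)$. Since $E^+\subset\tilde E$, the integrand in \eqref{e:diff} is nonpositive. Let $p\ge1/2$ and $t\in[r/2,r]$. On $[z,z+pt]$ the radius $\sqrt{P_+}$ lies in $[r,2r]$, so $\tilde G-G\ge c\xi$. Also $-1/2\le\tilde G\le1$ and $1-\tilde G\le C(1-p+\xi)$. These values of $t$ give the stated gain.

For $E^-$, fix $z_1$ with $P_-''\ge2$ on $[z_1,\infty)$. The function $\tilde P(w)-w^2$ is the tangent line at $z$ to $P_-(w)-w^2\sim-2\sqrt w$. Its value at $z_1$ tends to $-\infty$ with $z$, so $\tilde P(z_1)<0$ for large $r$. The component of $\tilde E$ above height $z_1$ is then contained in $E^-$, and it is the only component that our lines meet. Thus the integrand in \eqref{e:diff} is nonnegative.

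If $\xi\ge3(1-p)$, then $p\sigma\ge1+\xi/6$, and \eqref{e:quadric} gives a gain of $c\sqrt\xi$. If $\xi<3(1-p)$ and $p$ is close to $1$, then for $t\in[r,2r]$ we have
\[
\tfrac14(1-p)\le1-\tilde G\le3(1-p),\qquad G-\tilde G\ge c\xi .
\]
In this case \eqref{e:diff} gives a gain of $c\xi/\sqrt{1-p}$.

(b) We have $z-r\ge c(R_0)$. Let $\kappa>0$ be small compared with this number. For $t\ge T(\kappa,R_0)$ we have $Z(|x'+t\omega|)\le t+r\cos\varphi+\kappa$. On bounded sets $Z'$ stays away from $1$, so for $p$ close to $1$ the upward ray lies in $E^-$ for $0<t\le T$. It therefore lies in $E^-$ for $0<t<(z-\kappa-r\cos\varphi)/(1-p)$. Averaging in $\varphi$,
\[
h_p(x;E^-)\ge\log\frac{z-\kappa+\sqrt{(z-\kappa)^2-r^2}}{2(1-p)r}.
\]
Since $\Theta(p)+\log(2(1-p))\to0$ as $p\to1$, the claim follows for small $\kappa$.

(c) On $[2-\eps,\infty)$ we have $P_-''\ge-C\eps^{-2}$, and $P_-(2-\eps)<0$. So $E^-$ contains the tangent ellipsoid with $k=-C\eps^{-2}$. If $r\le1/2$, then $b\ge1/2$ at the relevant point, hence $b'\ge1/2$ and $p\sigma\ge1/(8r)$. Now apply \eqref{e:quadric}.
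\end{proof}

\subsection{Proof of Proposition \ref{p:limit}}

We will choose, in this order, a large $R_0$, a small $m\le1/4$, a small $\delta$, a large $R_1$, and a small $\eps$.

\medskip
\emph{Step 1: the sets.} Let $N_+=\eps^{-2/3}$ and $N_-=\eps^{-1/2}$. Let $F^\pm$ be the image of $E^\pm$ under the map $\hat x\mapsto x=N_\pm(\hat x',-\eps\hat x_3)$. Then
\begin{equation}\label{e:affine}
h_p(x;F^\pm)=h_{p/\eps}(\hat x;E^\pm).
\end{equation}
We have $F^+=\{z<r^{-1/2}-\eps r\}$. The set $F^-$ is a subgraph with slope at most $\eps$, whose boundary lies below $z=-\eps r$ by at most $2\min\{\sqrt\eps,r^{-1/2}\}$. Define $D^-=E^-\cup F^-$.

We obtain $D^+$ by rounding the edge of $E^+\cup F^+$. Write these two sets as $\{r<f_1(z)\}$ and $\{r<f_2(z)\}$, and put
\[
D^+=\{r<f(z)\},\qquad f=\tfrac12\big(f_1+f_2+j(f_1-f_2)\big),
\]
where $j$ is a fixed smooth convex function with $j(t)=|t|$ for $|t|\ge1/10$. This set contains $E^+\cup F^+$ and differs from it only where $1\le r\le2$.

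Both $f_i-zf_i'$ are positive, and $f'$ is a convex combination of the $f_i'$. So $f-zf'>0$, and $z/f(z)$ increases from $-\eps$ to $1$. This is (A1) for $D^+$. For $D^-$ it follows from $Z-rZ'>0$. Condition (A2) holds with $X^\pm$ equal to constant multiples of $r^{-1/2}e_3$ near each sheet of $\partial\C$.

\medskip
\emph{Step 2: the kernel.} Let $\nu=m\nu_0+\nu_1+m\nu_2$, where the $\nu_i$ are smooth probability measures supported on
\[
(\eps(1-\delta),\eps),\qquad(1-2\delta,1-\delta),\qquad(2,3),
\]
respectively. We call these slopes \emph{shallow}, \emph{grazing}, and \emph{steep}. Since $n=i$ on the support of $\nu_i$, the density $a_\nu$ is neutral. Fix $\nu_1$ and $\nu_2$ independently of $\eps$. We choose $\nu_0$ to make $a_\nu$ balanced.

For $p\ge1/2$ and $z\ge r/2$, the downward ray $x-t(\omega,p)$ enters the lower cone at the time $t_\omega$ solving $z-pt+\eps|x'-t\omega|=0$. Put $e_p(x)=\fint\log(t_\omega/r)\dd\omega$. Then
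\begin{equation}\label{e:entry}
e_p(x)=\log\frac z{pr}+O(\eps),\qquad|\partial_ze_p|\le\frac Cz .
\end{equation}
On the upper sheet of $\partial\C$, the values of $h_p$ for the three kinds of slopes are $\Theta(p)$, $\Theta(p)-e_p$, and $-e_p$. Their integral against $\nu$ is
\[
\mathfrak h=\log(1/\delta)+O(1).
\]

On the lower sheet, $h_p=\Theta(p/\eps)$ for shallow slopes and $h_p=O(1)$ for steep ones. A grazing upward ray can lie in the upper cone only if $\cos\varphi<0$ and $r/2\le t\le r/\delta$. So $0\le h_p\le\frac12\log(2/\delta)$ for grazing slopes. The balance condition therefore takes the form
\[
m\int\big(\Theta(p/\eps)-\Theta(p)\big)\dd\nu_0=Y,\qquad\tfrac12\log(1/\delta)-C\le Y\le\log(1/\delta)+C,
\]
with $Y$ independent of $\nu_0$. On the shallow interval the integrand starts below $\log(1/\delta)$ and tends to $+\infty$. Since $m\le1/4$, a suitable $\nu_0$ exists for small $\delta$.

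By \eqref{e:lines}, to prove \eqref{e:strict} for $a_\nu$ we must bound from below
\[
\mathcal G^\pm(x)=\pm\Big(\mathfrak h-\int h_p(x;D^\pm)\dd\nu\Big).
\]

\medskip
\emph{Step 3: the upper sheets for $r\ge R_0$.} Let $\xi=r^{-3/2}$. The set $D^\pm$ differs from the union of $E^\pm$ and the lower cone only within the layer
\[
\mathcal S=\{y:\ |y_3+\eps|y'||\le C|y'|^{-1/2},\ y_3\le C\}.
\]
This layer also contains the part of $E^+\cap\{y_3\le2\}$ outside the lower cone. Along a downward ray with $p\ge1/2$, the function $y_3+\eps|y'|$ decreases at rate at least $1/4$, and $|y'|\ge r|\sin\varphi|$. The ray thus spends time at most $C(r|\sin\varphi|)^{-1/2}$ in $\mathcal S$, all of it at $t\ge cr$. So $\mathcal S$ contributes $O(\xi)$ to $h_p$. By \eqref{e:entry}, $e_p(x)$ differs by $O(\xi)$ from its value on $\partial\C$.

For grazing slopes it follows that
\[
\pm\big(h_p(x;D^\pm)-h_p(x;E^\pm)+e_p(x)\big)\le C\xi .
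\]
Here the overlap of $E^+$ with the lower cone has the favorable sign. A steep line crosses $\partial E^\pm\cap\{y_3\ge2\}$ only at $x$, and it does not cross the rest of $\partial E^-$. Hence $h_p(x;D^\pm)=-e_p(x)+O(\xi)$ for steep slopes. A shallow line stays in $\{y_3+\eps|y'|\ge z-\eps r\}$, so it misses both $\mathcal S$ and the lower cone, and $h_p(x;D^\pm)=h_p(x;E^\pm)$. By Lemma \ref{l:model}(a),
\[
\mathcal G^\pm(x)\ge\xi\Big(\frac c{\sqrt{2\delta+\xi}}-C\Big)\ge\xi
\]
for a large absolute constant $R_0$ and all small $\delta$. We fix this $R_0$.

\medskip
\emph{Step 4: the upper sheet of $\partial D^-$ for $r\le R_0$.} Downward rays with $p\ge1/2$ enter $F^-$ at time $(z/p)(1+O(\sqrt\eps))$. For grazing slopes, Lemma \ref{l:model}(b) gives
\[
h_p(x;D^-)\ge\Theta(p)+\log p+c_0-C\sqrt\eps,
\]
while the value on the upper sheet of $\partial\C$ is $\Theta(p)+\log p+O(\eps)$. Steep slopes give $h_p\ge\log(r/z)-C$. Shallow slopes give $h_p\ge\log(1/r)-C$, by Lemma \ref{l:model}(c). The terms $\log r$ cancel, so
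\[
\mathcal G^-(x)\ge c_0-C(R_0)m-C\sqrt\eps\ge c_0/2
\]
for small $m$ and $\eps$. We fix this $m$.

\medskip
\emph{Step 5: the lower sheets for $r\ge R_1$.} The point $x$ lies on the lower sheet of a translate $\C+te_3$ with $|t|\le2r^{-1/2}$. In $B_{r/4}(x)$, this translate and $D^\pm$ are subgraphs with slope less than $1/2$. They therefore have the same trace there on every grazing or steep line through $x$. Elsewhere they differ only in layers of vertical thickness $C(r^{-1/2}+|y'|^{-1/2})$ around the sheets of $\partial\C$. So $\int h_p\dd(\nu_1+m\nu_2)$ differs from its value on the lower sheet of $\partial\C$ by at most
\[
C(\delta)\int_0^\infty\frac{r^{-1/2}+\varrho^{-1/2}}{(r+\varrho)^3}\,\varrho\dd\varrho\le C(\delta)r^{-3/2}.
\]

For shallow slopes, $h_p(x;D^-)\ge h_p(x;F^-)$. Also $h_p(x;D^+)=h_p(x;F^+)$, because points of the line satisfy $y_3\le r^{-1/2}+\eps|y'|$, whereas $y_3\ge c(1+|y'|)$ on $D^+\setminus F^+$. By \eqref{e:affine} and Lemma \ref{l:model}(a),(b),
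\[
\mathcal G^\pm(x)\ge c(R_0)\,m\min\{1,(N_\pm/r)^{3/2}\}-C(\delta)r^{-3/2}\ge r^{-3/2},
\]
provided $R_1$ is large in terms of $m$ and $\delta$, and $\eps$ is so small that $N_\pm\ge R_1$.

\medskip
\emph{Step 6: the lower sheet of $\partial D^-$ for $r\le R_1$.} For shallow slopes, \eqref{e:affine} and Lemma \ref{l:model}(b) give $h_p\ge\Theta(p/\eps)+\log(N_-/r)$. For grazing slopes, $h_p\ge0$. For steep slopes, the downward ray lies in $F^-$ and the upward ray lies in $E^-$ after time $C(R_1)$, so $h_p\ge\log r-C(R_1)$. Thus, for small $\eps$,
\[
\mathcal G^-(x)\ge m\log N_--C(\delta,R_1)\ge1 .
\]

\medskip
\emph{Step 7: the neck of $D^+$.} At the remaining points of $\partial D^+$ we have
\[
1\le r\le R_1,\qquad c(R_1)\le z\le(1-c_1)r,\qquad c_1=c_1(R_0)>0 .
\]
The complement of $D^+$ contains a ball of radius $cr$ tangent at $x$. Let $\mathbf n$ be the unit normal there. For $1/2\le p\le3$, the mean of $-\log|\mathbf n\cdot(\omega,p)|$ is bounded. So the range $|t|\le r$, together with the term $\log\kappa$, contributes at most $C$ to $h_p$. In particular, $h_p\le C$ for steep slopes.

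Suppose a grazing upward ray lies in $D^+$ at a time $t\ge C(R_0)r$. It is then in $E^+$, so $z+pt\ge t+r\cos\varphi-c_1r/2$. Therefore
\[
\delta t\le r\,(1-c_1/2-\cos\varphi).
\]
This excludes a fixed proportion $c_2(R_0)>0$ of the angles, and it forces $t\le2r/\delta$ for the others. Hence $h_p\le(1-c_2)\log(1/\delta)+C(R_0)$ for grazing slopes.

On a shallow line, $y_3+\eps|y'|\ge z/2$. The line reaches heights $y_3\le z/2$ only where $|y'|\ge z/(2\eps)-r$, and for small $\eps$ these points are outside $D^+$. At heights $y_3\ge z/2$ we have $(f^2)''\le C(R_1)$, and $|\sigma|\le C(R_1)$ at $x$. Comparison with \eqref{e:quadric} for $k=C(R_1)$ gives $h_p\le1$ for small $\eps$. Altogether,
\[
\mathcal G^+(x)\ge c_2\log(1/\delta)-C(R_0)\ge1
\]
if $\delta$ is small in terms of $R_0$. We can now fix $\delta$, then $R_1$, and then $\eps$. This proves \eqref{e:strict} for $a_\nu$.

\medskip
\emph{Step 8: ellipticity.} The density $a_{\nu_2}$ is not neutral. The density $a_{\nu_1}$ is neutral, and by Step 2 it is not balanced. Hence $\tilde a=1+t_1a_{\nu_1}+t_2a_{\nu_2}$ is balanced for suitable $t_1,t_2\in\R$. For small $t>0$, the density $a_*=a_\nu+t\tilde a$ is positive and balanced. It satisfies \eqref{e:strict}, by Lemma \ref{l:decay} applied to $\tilde a$. \qed

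\section{Homogeneous solutions for small $s$}\label{s:exact}

From now on, $\eps$, $a_*$, and $D^\pm$ are fixed, and constants may depend on them. Normalize so that $\int_{\Sp^2}a_*=2$, and let $\Sigma=\overline\C\cap\Sp^2$. Choose densities $b_1,b_2$ with zero integral over $\Sp^2$ such that
\[
\int_\Sigma b_1=1,\qquad\int_\Sigma b_2=0,\qquad H^{\rm up}_{b_2}-H^{\rm low}_{b_2}=1 .
\]
Suitable linear combinations of $a_*$, $a_{\nu_1}$, and $a_{\nu_2}$ have these properties. We work with
\[
a=a^\tau+s\mu b_1,\qquad a^\tau=a_*+\tau b_2,\qquad|\tau|\le\tau_0,\quad|\mu|\le\mu_0 .
\]
Here $\tau_0$ is so small that $a^\tau\ge a_*/2$, and $\mu_0$ is chosen below. For small $s$, the density $a$ is uniformly positive, with $\int_{\Sp^2}a=2$ and $\int_\Sigma a=1+s\mu$.

For $\zeta\ne0$, put
\[
\lambda_s(\zeta)=\frac1{2s}\log\int_{\Sp^2}(\zeta\cdot\theta)_+^{2s}a\dd\theta,\qquad\lambda_0(\zeta)=\int_{\{\zeta\cdot\theta>0\}}\log(\zeta\cdot\theta)\,a^\tau\dd\theta .
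\]
Every hemisphere has $a$-mass one, so $\lambda_s\to\lambda_0$ as $s\to0$. The convergence is locally smooth, since a rotation of $\theta$ moves the derivatives onto $a$.

The first lemma relates the Bernoulli condition to $H$.

\begin{lemma}\label{l:expand}
Let $D\in\{\C,D^\pm\}$. Let $s\to0$, and let the parameters $(\mu,\tau)$ converge. Let $V_s=(1+sw_s)(\rho_D)_+^s$, where $w_s$ is bounded, locally bounded in $C^\alpha(\overline D)$, and locally uniformly convergent to $w$. Suppose that $V_s(y)=v_s(y+X(y))$ outside a fixed ball, where $X=0$ for $\C$ and $X=X^\pm$ for $D^\pm$, and where $v_s$ is $s$-homogeneous with
\[
\int_{\Sp^2}v_s\,a=1+s\gamma+o(s).
\]
Then $s^{-1}LV_s$ converges, locally uniformly up to $\partial D$, to a continuous function $e$ on $\overline D$. The function $e+\gamma-w$ depends only on $\rho_D$ and $\tau$, and is continuous in $\tau$. Locally uniformly on $\partial D$,
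\begin{equation}\label{e:BH}
\frac1{2s}\log\frac{\B[V_s]}{c_s}\to e+\gamma+H_{a^\tau}(\cdot\,;D).
\end{equation}
\end{lemma}

\begin{proof}
For $x\in D$, \eqref{e:half} gives
\begin{equation}\label{e:sub}
s^{-1}LV_s(x)=\int\big[(1+sw_s(x))(\ell_x)_+^s(h)-V_s(x+h)\big]k_s(h)\dd h .
\end{equation}
By \eqref{e:basic}, the region $|h|<t$ contributes $O(t^{\alpha-2s})$. On $t<|h|<R$, the bracket tends to $\chi_{\{\ell_x>0\}}(h)-\chi_D(x+h)$ in $L^1$. The change of variables $y=x+h+X(x+h)$ gives
\begin{equation}\label{e:tail}
\begin{aligned}
\int_{|h|>R}V_s(x+h)k_s(h)\dd h&=\frac{R^{-s}}s\int_{\Sp^2}v_s\,a+O(R^{-1})\\
&=\frac1s-\log R+\gamma+o(1)+O(R^{-1}).
\end{aligned}
\end{equation}
Where $\nabla\rho_D\ne0$, the tail of the first term in \eqref{e:sub} has the same expansion, with $w(x)+\lambda_0(\nabla\rho_D(x))$ in place of $\gamma$. On that set, which contains a neighborhood of $\partial D$, we obtain locally uniform convergence to
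\[
e(x)=w(x)+\lambda_0(\nabla\rho_D(x))-\gamma+\lim_{R\to\infty}\int_{B_R}\big(\chi_{\{\ell_x>0\}}(h)-\chi_D(x+h)\big)k_0(h)\dd h .
\]
On compact subsets of $D$, use instead the constant $\rho_D(x)$ in place of $\ell_x$ in \eqref{e:sub}. The tail of the first term is then $s^{-1}-2\log R+w+\log\rho_D+o(1)$, and convergence follows again.

On $\partial D$, the last integral equals $-H_{a^\tau}(x;D)$. The left side of \eqref{e:BH} tends to $w+\lambda_0(\nabla\rho_D)$, which proves \eqref{e:BH}.
\end{proof}

We look for a solution of the form $(1+sw)\rho_+^s$, with $w$ homogeneous of degree zero. On $\Sigma$,
\begin{equation}\label{e:product}
s^{-1}L\big((1+sw)\rho_+^s\big)=(1+sw)F_s+\mathcal Tw,
\end{equation}
where
\[
F_s=s^{-1}L(\rho_+^s),\qquad\mathcal Tw(x)=\int(w(x)-w(y))\rho_+^s(y)K(x-y)\dd y .
\]
At boundary points of $\Sigma$, we define $F_s$ by \eqref{e:sub}. The next two lemmas give estimates that are uniform in $s$. Fix a smooth, radially nondecreasing cutoff $\eta$, equal to $0$ in $B_2$ and to $1$ outside $B_3$.

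\begin{lemma}\label{l:F}
We have $\|F_s\|_{C^\alpha(\Sigma)}\le C$.
\end{lemma}

\begin{proof}
By Euler's identity, $F_s(x)=\int f_x(x+h)k_s(h)\dd h$, where $f_x(y)=(\nabla\rho(x)\cdot y)_+^s-\rho_+^s(y)$. The part with kernel $(1-\eta)k_s$ is bounded, by \eqref{e:basic}. To estimate its oscillation, let $l=|x-\tilde x|$ be small. The region $|h|<\sqrt l$ contributes $O(l^{1/2-s})$ at each of the two points. For $\sqrt l\le t\le3$, \eqref{e:basic} and its proof show that $f_x(x+\cdot)-f_{\tilde x}(\tilde x+\cdot)$ has norm at most $Clt^2$ in $L^1(B_t)$. Summing over dyadic $t$ gives $O(l^{1/2-s})$ again.

Since $f_x$ is $s$-homogeneous, the remaining part is $\int_{\Sp^2}f_x(\theta)\mathcal K(x,\theta)\dd\theta$, where
\begin{equation}\label{e:mellin}
\mathcal K(x,\theta)=\int_0^\infty t^{2+s}(\eta k_s)(t\theta-x)\dd t=\frac{a(\theta)}s+O(1),\qquad|\nabla_x\mathcal K|\le C .
\end{equation}
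The map $x\mapsto f_x$ is bounded and Lipschitz into $L^1(\Sp^2)$. Finally,
\[
\frac1s\int_{\Sp^2}f_x\,a=\int_{\{\nabla\rho(x)\cdot\theta>0\}}\frac{(\nabla\rho(x)\cdot\theta)^s-1}s\,a-\int_\Sigma\frac{\rho^s-1}s\,a-\mu
\]
is uniformly bounded and Lipschitz, as one sees by rotating $\theta$.
\end{proof}

Let $\overline w=\int_\Sigma wa\big/\int_\Sigma a$.

\begin{lemma}\label{l:T}
For small $s$ and every $f\in C^\alpha(\Sigma)$, the equation $\mathcal Tw+\overline w=f$ has a unique solution in $C^\alpha(\Sigma)$. It satisfies
\[
\|w\|_{C^\alpha}\le C\|f\|_{C^\alpha},\qquad\|w-f\|_{L^\infty}\le Cs\|f\|_{C^\alpha}.
\]
\end{lemma}

\begin{proof}
Evaluating the equation at the extrema of $w$ gives $|\overline w|\le\|f\|_{L^\infty}$. If $f=0$, then $\mathcal Tw$ vanishes at a maximum point, so $w$ is constant and hence zero. This proves uniqueness.

For existence, replace $K$ by $K_\kappa(h)=\eta(h/\kappa)K(h)$, with $0<\kappa<1$. The operator on $C(\Sigma)$ is then multiplication by a positive Lipschitz function, plus an operator with values in the Lipschitz functions. So it is Fredholm of index zero, and solutions are Lipschitz when $f$ is. We prove $[w]_\alpha\le C[f]_\alpha$ for such solutions, uniformly in $\kappa$. This implies injectivity and hence solvability. Compactness then lets us send $\kappa\to0$ and approximate a general $f$.

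Let $M=[w]_\alpha>0$ be attained, so that $w(x)-w(\tilde x)=Ml^\alpha$ with $l=|x-\tilde x|>0$. Extend $w$ to $\Sp^2$ with the same seminorm, and then homogeneously. Put $l'=\max\{l,\kappa\}$, and split $K_\kappa=K_{l'}+(K_\kappa-K_{l'})$. The components of $\C$ are convex cones, so $\rho\ge c(\rho(x)+t)$ on a fixed proportion of each sphere $\partial B_t(x)$. Therefore
\[
Q:=\int\rho_+^s(y)K_{l'}(x-y)\dd y\ge c\,(l')^{-2s}(\rho(x)+l')^s\ge c\,(l')^{-s}.
\]
The kernel $K_{l'}$ contributes to $f(x)-f(\tilde x)$ the amount
\[
Ml^\alpha Q+\int(w(\tilde x)-w(y))\rho_+^s(y)\big(K_{l'}(x-y)-K_{l'}(\tilde x-y)\big)\dd y .
\]
The absolute value of this integral is at most
\[
CsMl\int_{l'}^\infty t^{\alpha-2-2s}(\rho(x)+t)^s\dd t\le CsMl^\alpha Q .
\]

The kernel $K_\kappa-K_{l'}$ vanishes unless $l'=l$, and in that case it is nonnegative and supported in $B_{3l}$. Let $O$ be a rotation with $Ox=\tilde x$ and $\|O-I\|=l$, and substitute $Oy$ for $y$ in the integral at $\tilde x$. We have
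\[
w(x)-w(y)\ge w(\tilde x)-w(Oy),\qquad|\rho_+^s(Oy)-\rho_+^s(y)|\le Cl^s,\qquad|a(Oh)-a(h)|\le Cl .
\]
So this kernel contributes at least $-CsMl^{\alpha-s}\ge-CsMl^\alpha Q$. In total, $[f]_\alpha\ge(1-Cs)MQ\ge cM$ for small $s$.

For the last estimate, the part of $\mathcal Tw$ with kernel $(1-\eta)K$ is $O(s)\|w\|_{C^\alpha}$. By \eqref{e:mellin}, the rest is $w-\overline w+O(s)\|w\|_{L^\infty}$.
\end{proof}

\begin{proposition}\label{p:exact}
For small $s$, there are parameters $(\mu_s,\tau_s)$ and an axially symmetric, $s$-homogeneous profile $u_s=(1+sw_s)\rho_+^s$ such that
\[
Lu_s=0\quad\text{in }\C,\qquad\B[u_s]=\B_s\quad\text{on }\partial\C\setminus\{0\},
\]
where $\B_s$ is a positive constant. As $s\to0$, we have $\tau_s\to0$, the numbers $\mu_s$ converge, and $w_s$ is bounded in $C^\alpha(\Sigma)$ and converges uniformly.
\end{proposition}

\begin{proof}
By Lemmas \ref{l:F} and \ref{l:T} and the contraction principle, the equation
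\[
\mathcal Tw+\overline w=-(1+sw)F_s
\]
has a unique solution for small $s$. It is bounded in $C^\alpha$, and $w=-F_s+O(s)$. By uniqueness and compactness, $w$ is axially symmetric and depends continuously on $(\mu,\tau)$ in the uniform norm. By \eqref{e:product}, $u=(1+sw)\rho_+^s$ satisfies $s^{-1}Lu=-\overline w$ on $\Sigma$. Its Bernoulli quantity takes two values, $\B^{\rm up}$ and $\B^{\rm low}$.

Apply Lemma \ref{l:expand} to $\rho_+^s$, for which $\gamma=\mu+\int_\Sigma a^\tau\log\rho$. It shows that $F_s\to F^\tau-\mu$, where $F^\tau$ is independent of $\mu$ and continuous in $\tau$. Then apply the lemma to $u$, for which $e$ is constant on $\Sigma$. We find that
\[
\Big(\overline w,\ \frac1{2s}\log\frac{\B^{\rm up}}{\B^{\rm low}}\Big)\to\Big(\mu-\int_\Sigma F^\tau a^\tau,\ \tau\Big),
\]
uniformly in $(\mu,\tau)$. Choose $\mu_0>\max_\tau|\int_\Sigma F^\tau a^\tau|$. For small $s$, the Poincar\'e--Miranda theorem gives a zero $(\mu_s,\tau_s)$ of the left side. These zeros converge to the unique zero of the right side, and the convergence of $w_s$ follows.
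\end{proof}

\section{Minimality of the singular cone}\label{s:min}

We use the kernel and the solution $u=u_s$ of Proposition \ref{p:exact}. Let $D=D^\pm$, $X=X^\pm$, and $\Phi=\mathrm{id}+X$. Choose a defining function $\rho_D$ equal to $\rho\circ\Phi$ outside a ball. Let $\chi$ be a smooth cutoff that vanishes near that ball and equals $1$ near infinity, and put
\[
V=\big(1+s\chi\cdot(w_s\circ\Phi)\big)(\rho_D)_+^s .
\]
Thus $V=u\circ\Phi$ outside a fixed ball. The next lemma shows that the expansion of Lemma \ref{l:expand} holds for $V$ with the weight required by \eqref{e:strict}.

\begin{lemma}\label{l:weighted}
As $s\to0$, the functions
\[
\mathcal E_s=\frac{\jb x^{3/2+s}}sLV\quad\text{on }D,\qquad\mathcal F_s=\frac{\jb x^{3/2}}{2s}\log\frac{\B[V]}{\B_s}\quad\text{on }\partial D
\]
converge uniformly to limits $\mathcal E_0$ and $\mathcal F_0$. The function $\mathcal E_0$ extends continuously to the closure of $D$ in the radial compactification of $\R^3$, and
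\begin{equation}\label{e:FE}
\mathcal F_0-\mathcal E_0=\jb x^{3/2}\big(H_{a_*}(x;D)-H_{a_*}(\C)\big)\qquad\text{on }\partial D .
\end{equation}
\end{lemma}

\begin{proof}
Lemma \ref{l:expand} applies to $V$ and to $u$ with the same $\gamma$. This gives locally uniform convergence and \eqref{e:FE}. By a diagonal argument, it remains to show that along any sequence with
\[
s\to0,\qquad R=|x|\to\infty,\qquad x/R\to\theta_0,
\]
the numbers $\mathcal E_s(x)$ and $\mathcal F_s(x)$ have finite limits that depend only on $\theta_0$.

For $x\in\partial D$ and $\zeta=\nabla\rho(\Phi(x))$, we have
\[
\mathcal F_s(x)=\jb x^{3/2}\big(\lambda_s(D\Phi(x)^T\zeta)-\lambda_s(\zeta)\big)\to\nabla\lambda_0(\nabla\rho(\theta_0))\cdot DX(\theta_0)^T\nabla\rho(\theta_0).
\]

For $x\in D$, we use the notation of \eqref{e:q}. If an integral outside a ball of radius $\kappa$ has the form $I_1\kappa^{-2s}+I_0+o(1)$ as $\kappa\to0$, we call $I_0$ its finite part. For a profile $f$, at points where it is positive, $s^{-1}Lf$ is minus the finite part of $f*k_s$. The balls may be replaced by the sets $\Psi(B_\kappa(y_0))$, since the integral of the kernel outside such a set is $I_1\kappa^{-2s}+O(\kappa^{1-2s})$. We rescale by $R$, change variables by $\Psi$, and subtract the equation $Lu(y_0)=0$. The omitted neighborhood of the origin has volume $O(\xi^2)$, so
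\[
\frac{R^{3/2+s}}sLV(x)=-\mathrm{f.p.}\int u\,q+O(\xi).
\]

Write $y=y_0+h$, $g=1+sw_s(y_0)$, $\zeta=\nabla\rho(y_0)$, and $\ell(h)=\rho(y_0)+\zeta\cdot h$. By \eqref{e:half}, the finite part of $\int\ell_+^sq^0$ is zero. Hence
\[
\begin{aligned}
\mathrm{f.p.}\int u\,q={}&\int_{|h|>1/2}u\,q+\int_{|h|<1/2}u\,(q-q^0)+\int_{|h|<1/2}(u-g\ell_+^s)\,q^0\\
&-g\int_{|h|>1/2}\big(\ell_+^s-(\zeta\cdot h)_+^s\big)q^0-\frac{2^sg}s\int_{\Sp^2}(\zeta\cdot\theta)_+^s\,q^0 .
\end{aligned}
\]
Along our sequence, $q$ and $q^0$ converge pointwise to limits determined by $\theta_0$, and $u\to\chi_\C$. The first two terms converge by \eqref{e:qbound} and dominated convergence. In the third, the region $|h|<t$ contributes $O(t^{\alpha-2s})$, by \eqref{e:basic}. In the fourth, the region $|h|>t$ contributes $O(1/t)$, by integration along lines parallel to $\zeta$. So these two terms converge as well.

For the last term, we use that $q^0$ is even to write
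\[
\frac1s\int_{\Sp^2}(\zeta\cdot\theta)_+^s\,q^0=\int_{\{\zeta\cdot\theta>0\}}\frac{(\zeta\cdot\theta)^s-1}s\,q^0+\frac1{2s}\int_{\Sp^2}q^0 .
\]
The first integral on the right converges. A linear change of variables in $\int_{|h|>1}k_s(Ah)\det A\dd h$ shows that
\[
\frac1{2s}\int_{\Sp^2}q^0=\int_{\Sp^2}\frac{|A^{-1}\theta|^{2s}-1}{2s\xi}\,a\dd\theta\to\int_{\Sp^2}\theta\cdot DX(\theta_0)\theta\;a_*\dd\theta .
\]
This completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
Since $\mathcal E_0$ is continuous on the compactification, there is a smooth function $\psi$, independent of $s$, with $|\psi|+\jb x|\nabla\psi|\le C\jb x^{-3/2}$ and
\begin{equation}\label{e:psi}
\frac{c_*}4\le\pm\big(\mathcal E_0+\jb x^{3/2}\psi\big)\le\frac{3c_*}4\qquad\text{on }\overline{D^\pm}.
\end{equation}
Define $U^\pm=(1+s\psi)V$. Then
\[
s^{-1}LU^\pm(x)=(1+s\psi(x))\,s^{-1}LV(x)+\int(\psi(x)-\psi(y))V(y)K(x-y)\dd y .
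\]
Recall that $K$ carries a factor $s$ and that $V\le C\jb y^s$. The region $|y-x|\le2\jb x$ therefore contributes $O(s)\jb x^{-3/2-s}$ to the integral, and so does the term $\psi(y)$ in the remaining region. As in \eqref{e:tail},
\[
\int_{|y-x|>2\jb x}V(y)K(x-y)\dd y=\jb x^{-s}(1+O(s)).
\]
By Lemma \ref{l:weighted}, we have the uniform limits
\[
\frac{\jb x^{3/2+s}}sLU^\pm\to\mathcal E_0+\jb x^{3/2}\psi,\qquad\frac{\jb x^{3/2}}{2s}\log\frac{\B[U^\pm]}{\B_s}\to\mathcal F_0+\jb x^{3/2}\psi .
\]
By \eqref{e:strict}, \eqref{e:FE}, and \eqref{e:psi}, we have $\pm(\mathcal F_0+\jb x^{3/2}\psi)\le-c_*/4$. Hence, for all small $s$,
\[
\pm LU^\pm>0\quad\text{in }D^\pm,\qquad\pm(\B_s-\B[U^\pm])>0\quad\text{on }\partial D^\pm .
\]
For large $|x|$ we also have $|U^\pm-u|\le C|X|^s+C|x|^{s-3/2}$, which tends to zero. After dividing $u$ and $U^\pm$ by $\B_s^{1/2}$, all hypotheses of Lemma \ref{l:crit} hold. So $\B_s^{-1/2}u$ is a strict global minimizer for the kernel $sk_s$, and a multiple of it is one for $k_s$. The bounds on $a$ are uniform because $a\to a_*$ smoothly.
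\end{proof}

\begin{proof}[Proof of Corollary \ref{c:main}]
(a) Let $d\ge4$, and let $K$ be the kernel of Theorem \ref{t:main}. The integral of $|(h,h'')|^{-d-2s}$ over $h''\in\R^{d-3}$ is $c|h|^{-3-2s}$. Let $\phi\in C_c^\infty(\R^{d-3})$ be even and nonnegative, with integral one. For small $t>0$,
\[
\hat K(h,h'')=t|(h,h'')|^{-d-2s}+\big(K(h)-ct|h|^{-3-2s}\big)|h|^{3-d}\phi(h''/|h|)
\]
is a smooth stable kernel with $\int\hat K\dd h''=K$. The last assertion of Lemma \ref{l:crit} applies.

(b) Let $K$ and $u$ be as in (a). For $R>5$, put
\[
\tilde u=u\chi_{B_R},\qquad T_R(x)=\int_{|y|>R}u(y)K(x-y)\dd y .
\]
Choose $\phi_1\in C_c^\infty(B_2)$ equal to $1$ on $B_1$, and $\phi_2\in C_c^\infty(B_4\setminus\overline{B_3})$ with $\int\phi_2=0$ and $\int\phi_2u=1$. Define
\[
\tilde K(x,y)=K(x-y)+(\phi_1T_R)(x)\,\phi_2(y)+(\phi_1T_R)(y)\,\phi_2(x).
\]
This kernel is symmetric, smooth off the diagonal, and equal to $K$ for $|x-y|\le1$. Since $T_R\to0$ uniformly on $B_2$, it is elliptic for large $R$.

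Let $w\in H^s(\R^d)$ vanish outside $B_1$. Replacing $u$ by $\tilde u$ adds $4\int wT_R$ to $\J_K(u+w)-\J_K(u)$. Replacing $K$ by $\tilde K$ then subtracts the same amount. Thus
\[
\J_{\tilde K}(\tilde u+w)-\J_{\tilde K}(\tilde u)=\J_K(u+w)-\J_K(u),
\]
and $\tilde u$ is the unique minimizer in $B_1$ with its exterior data.
\end{proof}

\end{document}
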